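# The cell-probe complexity of storing and sampling a permutation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine how many probes are needed to evaluate a permutation of $[n]$ stored in nearly optimal space. With $t\le(1-\varepsilon)\log n/\log\log n$ adaptive probes, $\log n!+\Omega(n/t)$ bits are necessary, even without inverse queries. With $O(\log n/\log\log n)$ probes, $\log n!+O(\log n)$ bits suffice, even with inverse queries. We also show that sampling an almost uniform permutation takes $\Theta(\log n/\log\log n)$ adaptive probes per output. This answers a question of Viola and of Alekseev, Göös, Myasnikov, Riazanov and Sokolov.

## 1. Introduction

Logarithms are binary, $n$ is sufficiently large, and
$$\ell_n=\frac{\log n}{\log\log n}.$$

**Storing.** A data structure encodes each $\pi\in S_n$ in $\log n!+r$ bits, divided into cells of $\Theta(\log n)$ bits. The number $r$ is its *redundancy*. A query $\pi(i)$ is answered deterministically with at most $t$ adaptive probes. As usual in the cell-probe model, computation is free and the query algorithm may be non-uniform.

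**Sampling.** A *depth-$t$ forest* is a map $F=(F_1,\dots,F_n):\Sigma^M\to[n]^n$ in which each $F_i$ is computed with at most $t$ adaptive probes. The number $M$ of cells is unrestricted. Let $\Delta(F)$ be the total variation distance between $F(x)$, for uniform $x$, and a uniform permutation. Following Viola [V20], Alekseev et al. [AGMRS, Question 1] ask for the least depth that achieves $\Delta(F)\le1\%$ with $\Sigma=[n]$. They also ask whether better succinct data structures exist when only $\pi(i)$ is required.

### Best previous results

- **Storing, upper bounds.** A plain array has constant query time and redundancy $\Theta(n)$. Munro, Raman, Raman and Rao [MRRR, Proposition 3.3] support $\pi$ and $\pi^{-1}$ with $O(\ell_n)$ probes and redundancy $O(n(\log\log n)^3/\log^2n)$.
- **Storing, with inverse queries.** Golynski [G09] proved $r=\Omega(n\log n/(tt'))$ when $\pi$ and $\pi^{-1}$ take $t,t'\le\ell_n/16$ probes. His argument needs both kinds of query.
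- **Storing, forward queries only.** Alekseev et al. [AGMRS] proved $r\ge n^{\Omega(1)}$ for $t\le(\log n)^{1/2-\varepsilon}$.
- **Sampling, lower bound.** The same paper proves $\Delta(F)\ge1-\exp(-n^{\Omega(1)})$ for $t\le(\log n)^{1/2-\varepsilon}$.
- **Sampling, upper bounds.** Czumaj [C15] gives depth $O(\log^2n)$. A recent preprint [O26] proves that the Thorp shuffle mixes in $O(\log n)$ rounds when $n$ is a power of two. Grouping $\frac12\log\log n$ rounds per probe turns this into depth $O(\ell_n)$ for those $n$.

### New results

**Theorem 1 (lower bound).** Fix $\varepsilon\in(0,1)$ and $C\ge1$. There is $c_0>0$ such that the following hold whenever $1\le t\le(1-\varepsilon)\ell_n$ and cells take at most $n^C$ values.

(a) Every depth-$t$ forest has $\Delta(F)\ge1-2^{-c_0n/t}$.

(b) Every data structure that answers $\pi(i)$ in $t$ probes has redundancy at least $c_0n/t$. More generally, if it also stores an arbitrary $a$-bit string, it needs $\log n!+a+c_0n/t$ bits, however slowly that string is decoded.

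**Theorem 2 (upper bound).** A permutation can be stored in $\log n!+\log n+\log\log n+5$ bits so that $\pi(i)$ and $\pi^{-1}(i)$ each take $O(\ell_n)$ probes in the worst case.

Thus Theorem 2 lowers the redundancy of [MRRR] from $n/\log^{2-o(1)}n$ to $O(\log n)$ at the same asymptotic query time.

**Corollary 3.**

1. For every redundancy $r$ with $2\log n\le r=o(n/\ell_n)$, the optimal query time is $\Theta(\ell_n)$, with or without inverse queries.
2. The optimal redundancy for constant-time forward queries is $\Theta(n)$.
3. The least depth needed to sample a permutation within distance $1\%$ is $\Theta(\ell_n)$.

Items 1 and 2 follow from the two theorems and the plain array. Item 3 follows from Theorem 1(a) and the sampler at the end of Section 3. Its main new content is the lower bound, although our sampler works for all $n$ and does not rely on [O26].

### Where the ideas come from

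We adapt the two arguments that Hu, Kuszmaul, Liang, Yu, Zhang and Zhou [HKL+] developed for static retrieval.

Their lower bound is an encoding dichotomy. Either the queries make too little use of the memory, and the answers can be compressed, or they use so much of it that the instance is exponentially atypical. They measure use by the number of probed cells. We measure it by the number of *rigid* cells, those whose overwriting usually creates a collision.

Their upper bound combines two families of sparse random constraints, one handling small sets and the other handling large sets. We do the same with two switching networks in place of linear equations. Theorem 1(b) also shows a difference between the two problems: storing an extra array removes almost all the redundancy of retrieval, but not that of permutations.

Several other ideas deserve credit. An entropy-versus-collision dichotomy appears in [AGMRS], and deleting cells is Golynski's method. Lemma 4 is in the spirit of the satisfiability coding lemma [PPZ]. The reduction from sampling lower bounds to space lower bounds is Viola's [V12]. Section 3 uses the Fourier method of [DS], and Section 4 combines expanders with random tables in the spirit of Siegel [S89].

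## 2. The lower bound

Fix a depth-$t$ forest $F$ as in Theorem 1. Let $q=|\Sigma|$, let $\mu$ be the uniform measure on $\Sigma^M$, and put
$$b=\lceil C\log n\rceil,\qquad \kappa=\frac{\varepsilon n\log n}{4b}=\Theta(n).$$
We refer to $F_i$ as query $i$. Write $Q_c(x)$ for the set of queries that probe cell $c$ on memory $x$. Write $x^{c\to a}$ for $x$ with cell $c$ overwritten by $a$.

A memory $x$ is *valid* if $F(x)\in S_n$. For valid $x$, a cell $c$ is *rigid* if $x^{c\to a}$ is invalid for more than half of the symbols $a\in\Sigma$.

Both lemmas below use the same experiment. Given a random memory $X$, choose a set $E$ of *erased* cells. Each cell is erased with probability $p$, independently of the other cells and of $X$. The *view* is $Y=(E,X_{[M]\setminus E})$. For $c\in E$, let $Y^{c\to a}$ be the view with $a$ filled in at $c$. A query *finishes* on a partial memory if it never probes a missing cell.

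### 2.1 Memories with many rigid cells are rare

**Lemma 4.** Let $G_1$ be the set of valid memories with more than $\kappa$ rigid cells. Then $\mu(G_1)\le2^{-\kappa/(16t)}$.

*Proof.* Assume $G_1\neq\emptyset$. Let $X$ be uniform on $G_1$ and take $p=1/(4t)$.

For $c\in E$, call a symbol $a$ *refuted at $c$* if two distinct queries finish on $Y^{c\to a}$ with the same answer. Let $\rho_c$ be the fraction of symbols refuted at $c$. The refuted symbols are determined by $Y$, and the true symbol $X_c$ is never refuted. Since $\log(1-\rho)\le-\rho$,
$$
\log|G_1|=H(X\mid E)\le \mathbb E\Big[(M-|E|)\log q+\sum_{c\in E}\log\big(q(1-\rho_c)\big)\Big]
\le M\log q-\mathbb E\sum_{c\in E}\rho_c .
$$

Now fix $X=x$, a rigid cell $c$, and a symbol $a$ for which $x^{c\to a}$ is invalid. Two queries have the same answer on $x^{c\to a}$, and together they probe at most $2t$ cells. With probability at least $p(1-2tp)=p/2$, cell $c$ is erased and no other cell that they probe is erased. In that event $a$ is refuted at $c$.

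At least half of the symbols at each rigid cell are of this kind. Hence
$$\mathbb E\sum_{c\in E}\rho_c\ge \frac{\kappa p}4=\frac{\kappa}{16t}.\qquad\blacksquare$$

### 2.2 Memories with few rigid cells are compressible

Let $G_\pi$ be the set of memories $x$ with $F(x)=\pi$ and at most $\kappa$ rigid cells. Put
$$\alpha=\sum_{\pi\in S_n}\min\{\mu(G_\pi),1/n!\}.$$

**Lemma 5.** $\alpha\le2^{-\varepsilon^2n\log n/(32t^2)}$.

*Proof.* Assume $\alpha>0$ and let $R=\log(1/\alpha)$. Draw $\Pi=\pi$ with probability $\min\{\mu(G_\pi),1/n!\}/\alpha$, and then draw $X$ uniformly from $G_\Pi$. (This reweighting also appears in [H26].) Every value of $\Pi$ has probability at most $1/(\alpha n!)$, and every value of $X$ has probability at most $q^{-M}/\alpha$. Therefore
$$H(\Pi)\ge\log n!-R,\qquad H(X)\ge M\log q-R.\tag{1}$$
Take $p=\varepsilon/(8t^2)$. We bound $H(\Pi\mid Y)$ from both sides.

**Lower bound on $H(\Pi\mid Y)$.** The unerased cells have entropy at most $(1-p)M\log q$ given $E$, so
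$$H(X\mid Y)\ge H(X)-(1-p)M\log q.$$
For each fixed $E$, the chain rule gives
$$H(X_E\mid X_{[M]\setminus E},\Pi)\le\sum_{c\in E}H(X_c\mid X_1,\dots,X_{c-1},\Pi).$$
Averaging over $E$ gives $H(X\mid Y,\Pi)\le pH(X\mid\Pi)=p(H(X)-H(\Pi))$. Since $\Pi=F(X)$, these bounds and (1) yield
$$
\begin{aligned}
H(\Pi\mid Y)&=H(X\mid Y)-H(X\mid Y,\Pi)\\
&\ge pH(\Pi)-(1-p)\big(M\log q-H(X)\big)\ \ge\ p\log n!-R.
\end{aligned}\tag{2}
$$

**An encoding of $\Pi$ given $Y$.** For $c\in E$, let $B_c\subseteq Q_c(X)$ be the set of queries *blocked at $c$*, meaning that $c$ is the first erased cell they probe. Define the list
$$\Lambda_c=\{j\in[n]:\ \text{for at least $q/4$ symbols $a$, some query in $B_c$ finishes on $Y^{c\to a}$ with answer $j$}\}.$$
Both $B_c$ and $\Lambda_c$ are determined by $Y$. Each symbol yields at most $|B_c|$ answers, so $|\Lambda_c|\le4|B_c|$.

Call $c$ *special* if it is rigid for $X$ or $|Q_c(X)|>b$. This depends only on $X$, and at most $\kappa+nt/b$ cells are special. Call a query $i\in B_c$ *lost* if either

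- $c$ is special and $i$ probes another erased cell on $X$, or
- $c$ is not special and $\Pi(i)\notin\Lambda_c$.

The message treats the cells $c\in E$ with $B_c\ne\emptyset$ in increasing order. It gives one bit saying whether $c$ is special and, if so, gives $X_c$ in $b$ bits. Then, for each $i\in B_c$, it gives one bit saying whether $i$ is lost, followed by:

- $\Pi(i)$ in $\lceil\log n\rceil$ bits, if $i$ is lost;
- nothing, if $i$ is not lost and $c$ is special, since the decoder can now finish the query;
- the index of $\Pi(i)$ in $\Lambda_c$, in $\lceil\log 4b\rceil$ bits, otherwise.

Unblocked queries finish on $Y$. So, given $Y$, this is a prefix-free message that determines $\Pi$.

**Few queries are lost.** Fix $X=x$, a query $i$, and a cell $c$ that $i$ probes on $x$. Condition on $c\in E$. If $c$ is special, the probability that $i$ probes another erased cell is at most $pt$.

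Suppose $c$ is not special, and let $j=F_i(x)$. Since $c$ is not rigid, the set $A=\{a:x^{c\to a}\text{ is valid}\}$ has size at least $q/2$. For $a\in A$, let $i_a$ be the query whose answer on $x^{c\to a}$ is $j$.

The query $i_a$ probes $c$ on $x^{c\to a}$. Otherwise it would have the same run on $x$, and would be a second query answering $j$ there, contrary to the validity of $x$.

Call $a\in A$ *spoiled* if $i_a$, run on $x^{c\to a}$, probes an erased cell other than $c$. Each $a$ is spoiled with probability at most $pt$. By Markov's inequality, with probability at least $1-2pt$ at most half of $A$ is spoiled. For every unspoiled $a$, the query $i_a$ lies in $B_c$ and finishes on $Y^{c\to a}$ with answer $j$. Hence $j\in\Lambda_c$ with probability at least $1-2pt$.

There are at most $nt$ pairs $(i,c)$, so the expected number of lost queries is at most
$$nt\cdot p\cdot2pt=p\,\varepsilon n/4.$$

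**Length of the message.** In expectation at most $ptn$ queries are blocked. Flags and list indices cost at most $\log b+5$ bits per blocked query. The contents of special cells cost at most $p(\kappa b+nt)$ bits in expectation. Since $t(\log b+6)\le(1-\varepsilon+o(1))\log n$,
$$
H(\Pi\mid Y)\le p\Big(\kappa b+nt(\log b+6)+\frac{\varepsilon n}4\lceil\log n\rceil\Big)
\le p\Big(1-\frac\varepsilon2+o(1)\Big)n\log n .
$$
Comparing with (2) gives $R\ge p\,(\varepsilon/4)\,n\log n$, as claimed. $\blacksquare$

### 2.3 Proof of Theorem 1

By Lemmas 4 and 5,
$$
1-\Delta(F)=\sum_{\pi\in S_n}\min\{\mu(F^{-1}(\pi)),1/n!\}\le\mu(G_1)+\alpha\le2^{-\kappa/(16t)}+2^{-\varepsilon^2n\log n/(32t^2)}.
$$
Since $\kappa=\Theta(n)$ and $t\le\log n$, this proves (a).

For (b), suppose the structure uses $S=\log n!+a+r$ bits, where necessarily $r\ge0$. Pad the last cell with ignored bits. Extend the query algorithms to all memory contents, stopping after $t$ probes and answering arbitrarily where they are undefined. This gives a depth-$t$ forest $F$.

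Each $\pi$ has at least $2^a$ encodings, so $\mu(F^{-1}(\pi))\ge2^{a-S}=2^{-r}/n!$. Thus $1-\Delta(F)\ge2^{-r}$, and (a) gives $r\ge c_0n/t$. $\blacksquare$

## 3. A mixing network

Put $k=\lceil\ell_n\rceil$. A *switch* is a subset of $[n]$ of size $k$ or $k+1$, and a *setting* of the switch is a permutation of that subset. Since $k!$ and $(k+1)!$ are both $n^{1+o(1)}$,
$$\text{every switch has between } n^{1/2}\text{ and } n^2\text{ settings.}\tag{3}$$

A *layer* is a family of disjoint switches, and a *network* is a sequence of layers. Setting all switches and applying the layers in order produces a permutation of $[n]$. Evaluating that permutation or its inverse at one point requires at most one setting per layer.

**Proposition 6.** For every fixed $s>0$ there is a network with $O(\ell_n)$ layers and $O(n)$ switches whose output law $P$, under independent uniform settings, satisfies
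$$n!\sum_\pi P(\pi)^2\le1+O(n^{-s}).$$

We use standard facts about representations of $S_n$ (see [Sa]). Let $V_\lambda$ be the irreducible representation indexed by the partition $\lambda$, and let $d_\lambda$ be its dimension. For $n\ge5$, all of these except the trivial and sign representations have $d_\lambda\ge n-1$. We also use the theorem of Liebeck and Shalev [LS] that, for fixed $s>0$,
$$\sum_{\lambda\vdash n}d_\lambda^{-s}=2+O(n^{-s}).\tag{4}$$

Partition $[n]$ into consecutive intervals of size $k$ or $k+1$, called *blocks*. Let $K\le S_n$ be the subgroup preserving each block, and put $\theta_\lambda=\dim(V_\lambda^K)/d_\lambda$, where $V_\lambda^K$ is the subspace fixed by $K$.

**Lemma 7.** Let $\gamma=\log k/(80\log n)$. If $d_\lambda>1$, then $\theta_\lambda\le d_\lambda^{-\gamma}$.

*Proof.* Write $d=d_\lambda$. Record a standard Young tableau of shape $\lambda$ by listing the rows that contain $1,\dots,n$. This shows that $d$ counts the *lattice words* of content $\lambda$: words with $\lambda_y$ copies of each letter $y$, in which every prefix has at least as many $y$'s as $(y+1)$'s.

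Call a lattice word *flat* if it is non-increasing within each block. By Young's rule, $\dim V_\lambda^K$ counts the semistandard tableaux of shape $\lambda$ whose content is the list of block sizes. Numbering equal entries from left to right maps these tableaux injectively to flat words. So it suffices to count flat words.

A *change* is a pair of adjacent positions with different letters. Put $u=\lfloor\log d/(4\log n)\rfloor$ and $v=u+1$. A lattice word starts with $1$ and is determined by the position and new letter of each change. Hence at most $n^{2u}\le\sqrt d$ lattice words have at most $u$ changes.

Consider a flat word with at least $v$ changes. Let $I$ count the changes inside blocks. For $\sigma\in\{0,1\}$, let $J_\sigma$ count the indices $j\equiv\sigma\pmod 2$ for which blocks $j$ and $j+1$ are both constant and carry different letters. Every other change lies at the boundary of a non-constant block, so there are at most $2I$ other changes. Thus $3I+J_0+J_1\ge v$, and one of $I,J_0,J_1$ is at least $v/5$.

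*Words with $I\ge v/5$.* Any rearrangement of a flat word within its blocks is a lattice word. Indeed, the non-increasing order puts all the $(y+1)$'s of a block before all its $y$'s, which is the worst order for the prefix condition.

A block of size $h$ with $e$ internal changes has $e+1$ distinct letters. Its number of rearrangements is therefore at least
$$h!/(h-e)!\ge(h!)^{e/h}\ge k^{e/2}.$$
So the flat word gives at least $k^{v/10}$ lattice words, and sorting the blocks recovers it from any of them. There are thus at most $dk^{-v/10}$ flat words of this type.

*Words with $J_\sigma\ge v/5$, for a fixed $\sigma$.* The pairs of blocks counted by $J_\sigma$ are disjoint. Each reads $y^hz^{h'}$ with $y\neq z$. Independently for each pair, replace it by
$$y^a\,z\,y^{h-a}\,z^{h'-1}\qquad\text{for some }1\le a\le h-2.$$
The result is a lattice word. Only the relative order of $y$'s and $z$'s has changed, and moving $z$ earlier could violate the prefix condition only if $z=y+1$. In that case the preceding $y^a$ compensates for it.

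The first block of each modified pair is now non-monotone and reveals $y$ and $z$. All other blocks with index $\equiv\sigma \pmod 2$ remain monotone. So the original word can be recovered. Each such flat word gives at least $(k-2)^{v/5}\ge k^{v/10}$ lattice words, so again there are at most $dk^{-v/10}$ of them.

Altogether, since $v>\log d/(4\log n)$,
$$\theta_\lambda\le d^{-1/2}+3k^{-v/10}\le4d^{-2\gamma}.$$
Finally, $d\ge\sqrt n$ gives $d^\gamma\ge k^{1/160}\ge4$ for large $n$. $\blacksquare$

*Proof of Proposition 6.* Take $L=\lceil(2+s)/\gamma\rceil=O(\ell_n)$ and independent uniform $g_1,\dots,g_L\in S_n$. The switches of layer $j$ are the images of the blocks under $g_j$. There are at most $Ln/k=O(n)$ switches.

A uniformly set layer $j$ is a uniform element of $g_jKg_j^{-1}$. Its average action on the unitary representation $V_\lambda$ is the orthogonal projection $A_{\lambda,j}$ onto $g_jV_\lambda^K$. By Plancherel's formula,
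$$n!\sum_\pi P(\pi)^2=\sum_\lambda d_\lambda\,\|A_{\lambda,L}\cdots A_{\lambda,1}\|_{\rm HS}^2 .$$

Schur's lemma gives $\mathbb E_{g_j}A_{\lambda,j}=\theta_\lambda\,\mathrm{Id}$. Hence, for every fixed matrix $B$,
$$\mathbb E_{g_j}\|A_{\lambda,j}B\|_{\rm HS}^2=\mathbb E_{g_j}\operatorname{tr}(B^*A_{\lambda,j}B)=\theta_\lambda\|B\|_{\rm HS}^2.$$
The expectation of $n!\sum_\pi P(\pi)^2$ is therefore $\sum_\lambda d_\lambda^2\theta_\lambda^L$.

The trivial representation contributes $1$. The sign representation contributes $0$, since $K$ contains a transposition. By Lemma 7 and (4), the others contribute at most $\sum_{d_\lambda>1}d_\lambda^{-s}=O(n^{-s})$. Some choice of $g_1,\dots,g_L$ does at least as well as the average. $\blacksquare$

**The sampler.** Fix an integer $A\ge1$ and take $s=2A+2$. By Cauchy–Schwarz, $P$ is within distance $O(n^{-A-1})$ of uniform. Give each switch its own $A+4$ cells over $[n]$, and map their contents as evenly as possible onto its settings. By (3), this adds error at most $n^{-A-2}$ per switch. We obtain a forest of depth $O(\ell_n)$ with $\Delta(F)\le n^{-A}$.

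## 4. The data structure

Storing the settings of the mixing network would waste a constant factor in space. We instead compute every setting from a constant number of fields of a memory that has only
$$S=\lceil\log n!\rceil$$
bits. We then show that a constant fraction of all permutations arise in this way.

Split the $S$ bits as evenly as possible into $m=\lceil n/4\rceil$ *fields*. Since $S=n\log n-(\log e+o(1))n$,
$$\text{every field takes between } n^3\text{ and } n^4\text{ values.}\tag{5}$$

### 4.1 Two networks

The *mixer* is the network of Proposition 6 with $s=1$. It has $N\le C_0m$ switches for a constant $C_0\ge1$, and it satisfies $\sum_\pi P(\pi)^2\le2/n!$.

To define the *butterfly*, put $h=\lfloor\log n/\log k\rfloor=(1+o(1))k$. Place $\lfloor n/k^h\rfloor$ disjoint copies of the grid $[k]^h$ in $[n]$. They cover at least $n/2$ points. For $j=1,\dots,h$, the switches of layer $j$ are the grid lines in direction $j$. There are at least $hn/(2k)\ge m$ switches.

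**The permutation computed by the butterfly determines all its settings.** Indeed, after $j$ layers a point has its final first $j$ coordinates and its original remaining coordinates. Its two endpoints therefore determine its whole trajectory.

### 4.2 Connecting fields to switches

**Lemma 8.** There are constants $\eta>0$ and $D$, and sets $\Gamma(z)\subseteq[m]$ of size at most $D$ for all switches $z$ of the two networks, with the following properties.

(i) If $T\subseteq[m]$ and $|T|\le\eta m$, then at least $12|T|$ butterfly switches $z$ have $\Gamma(z)\cap T\ne\emptyset$.

(ii) If $U\subseteq[m]$ and $|U|\le(1-\eta)m$, then at most $|U|/2$ mixer switches $z$ have $\Gamma(z)\subseteq U$.

*Proof.* (i) Put $\eta=1/(576e^{13})$. Select $m$ butterfly switches and connect them to the fields by $14$ independent uniform perfect matchings. The other butterfly switches get $\Gamma(z)=\emptyset$.

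For $1\le\tau\le\eta m$, the probability that some $\tau$ fields have all their neighbours within a set of $12\tau$ switches is at most
$$\binom m\tau\binom m{12\tau}\Big(\frac{12\tau}m\Big)^{14\tau}\le\Big(\frac{144e^{13}\tau}m\Big)^\tau\le4^{-\tau}.$$
These probabilities sum to less than $1$.

(ii) Let each mixer switch choose $D\ge14$ fields independently and uniformly. The claim holds for $U=\emptyset$. For $1\le u\le(1-\eta)m$, put $v=\lfloor u/2\rfloor+1$, so that $u/2\le v\le u$. The probability that some $U$ of size $u$ fails is at most
$$\binom mu\binom Nv\Big(\frac um\Big)^{Dv}\le\Big(\frac{em}u\Big)^u\Big(\frac{2eC_0m}u\Big)^u\Big(\frac um\Big)^{Du/2}\le\big(2e^2C_0(1-\eta)^{D/2-2}\big)^u .$$
For a large enough constant $D$, this is at most $4^{-u}$. Again the sum is less than $1$. $\blacksquare$

Fix these sets. Give each switch $z$ a *table* $\varphi_z$ that maps the contents of the fields in $\Gamma(z)$ to a setting of $z$. A memory $x\in\{0,1\}^S$ then sets both networks. Let $\psi(x)$ be the mixer's permutation, let $\beta(x)$ be the butterfly's, and define
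$$\Phi(x)=\beta(x)\circ\psi(x).$$

### 4.3 The image is large

**Lemma 9.** For some choice of tables, $\Phi$ takes at least $n!/10$ values.

*Proof.* Choose all table entries independently and uniformly. Fix $x$. We show that the expected number of memories $x'$ with $\Phi(x')=\Phi(x)$ is at most $10$.

Given $x'$, let $T$ be the set of fields in which it differs from $x$, and let $U=[m]\setminus T$. Call a switch $z$ *live* if $\Gamma(z)$ meets $T$, and *dead* otherwise. A live switch receives two independent uniform settings under $x$ and $x'$. A dead switch receives the same uniform setting under both. Different switches are independent.

*Small differences: $|T|=\tau\le\eta m$.* Condition on all settings except those of the live butterfly switches under $x'$. The equation $\Phi(x')=\Phi(x)$ now prescribes $\beta(x')$, and hence prescribes all the remaining settings. By Lemma 8(i) and (3), it holds with probability at most $n^{-6\tau}$. By (5), these $x'$, including $x'=x$, contribute at most
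$$\sum_{\tau\ge0}\binom m\tau n^{4\tau}n^{-6\tau}\le\sum_{\tau\ge0}n^{-\tau}\le2 .$$

*Large differences: $|U|=u<(1-\eta)m$.* Condition on all butterfly settings. The equation becomes $\psi(x')=g\circ\psi(x)$ for a fixed $g\in S_n$. If all mixer switches were live, its probability would be
$$\sum_\pi P(\pi)P(g\pi)\le\sum_\pi P(\pi)^2\le2/n!.$$

The true joint law of the mixer settings is this independent law conditioned on agreement at every dead switch. By Lemma 8(ii) and (3), the conditioning event has probability at least $(n^{-2})^{u/2}=n^{-u}$. So the equation holds with probability at most $2n^u/n!$.

By (5), at most $2^Sn^{-3u}$ memories agree with $x$ on a given $U$. Since $2^S\le2\,n!$, these $x'$ contribute at most
$$\sum_{u\ge0}\binom mu\,2^Sn^{-3u}\cdot\frac{2n^u}{n!}\le4\sum_{u\ge0}n^{-u}\le8 .$$

Summing over $x$, some choice of tables has at most $10\cdot2^S$ ordered pairs $(x,x')$ with $\Phi(x)=\Phi(x')$. By Cauchy–Schwarz, the image of $\Phi$ then has size at least $2^{2S}/(10\cdot2^S)\ge n!/10$. $\blacksquare$

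### 4.4 Proof of Theorem 2

Fix tables as in Lemma 9, and let $\mathcal I$ be the image of $\Phi$. Choose $J=\lceil10n\ln n\rceil$ independent uniform permutations $\sigma_1,\dots,\sigma_J$. A given $\pi$ lies outside every $\sigma_j\mathcal I$ with probability at most
$$0.9^J\le n^{-n}<1/n!.$$
So we can fix the $\sigma_j$ so that these translates cover $S_n$. The networks, the sets $\Gamma(z)$, the tables and the $\sigma_j$ depend only on $n$. They are part of the query algorithm.

To store $\pi$, write down a pair $(j,x)$ with $\pi=\sigma_j\circ\Phi(x)$. This takes
$$S+\lceil\log J\rceil\le\log n!+\log n+\log\log n+5$$
bits.

To compute $\pi(i)$, trace $i$ through the mixer and the butterfly, then read $j$ and apply $\sigma_j$. There are $O(\ell_n)$ layers. Each requires at most $D$ fields, and each field, like $j$, occupies $O(1)$ cells. To compute $\pi^{-1}(i)$, apply $\sigma_j^{-1}$ and trace backwards. $\blacksquare$

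## 5. What remains open

Theorem 2 is a cell-probe result. Its query algorithm uses input-independent tables of polynomial size, obtained by the probabilistic method, and we give no efficient encoder. An explicit word-RAM version is open.

For $1\ll t\ll\ell_n$, the optimal redundancy for forward queries lies between $\Omega(n/t)$ and $O(n)$, and we do not close this gap. We also do not determine the leading constant of the threshold $\Theta(\ell_n)$, beyond showing that it is at least $1$.
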